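\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

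\title[Many hyperbolic 3-manifolds do not virtually bound]{Many hyperbolic 3-manifolds do not virtually bound geometrically}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that if a hyperbolic $3$-manifold, closed or cusped, is commensurable with the geodesic boundary of a hyperbolic $4$-manifold, then its invariant trace field is closed under complex conjugation, and so has even degree. The obstruction comes from the Bloch invariant. It excludes all hyperbolic twist knots but the figure-eight, and all but finitely many Dehn fillings of any given cusp of any hyperbolic $3$-manifold. This extends work of Kolpakov, Reid and Riolo from single-cusped manifolds to whole commensurability classes. \\

\noindent
\textit{2020 AMS Classification:} 57K32, 57R90, 19F27, 11G50.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Throughout, a hyperbolic manifold is connected, orientable and complete, and has finite volume. It may be closed or cusped.

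A hyperbolic $3$-manifold $M$ \emph{bounds geometrically} if it is the whole totally geodesic boundary of a hyperbolic $4$-manifold, and it \emph{embeds geodesically} if it is a totally geodesic hypersurface of one. Many examples of both kinds have been constructed, see for instance \cite{FKR, KRS, KRS2, LR2, S}. We say that $M$ \emph{virtually bounds} if some manifold commensurable with $M$ bounds geometrically.

Two obstructions to bounding are known. Long and Reid \cite{LR} proved that the geodesic boundary of a compact hyperbolic $4$-manifold has integral $\eta$-invariant. Kolpakov, Reid and Riolo \cite{KRR} proved that the non-rectangular cusps of a geometric boundary come in isometric pairs. They deduced that a \emph{single-cusped} manifold cannot bound if its invariant trace field has odd degree. Neither condition is a commensurability invariant. The first would exclude a whole commensurability class of closed manifolds if its Chern--Simons invariants were irrational. By Neumann and Yang \cite{NY1}, such irrationality holds for fields of odd degree under a conjecture of Ramakrishnan. To our knowledge, no hyperbolic $3$-manifold has been proved not to virtually bound.

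Our aim is to give an unconditional obstruction that depends only on the commensurability class. Let $k(M)\subset\C$ be the invariant trace field of $M$, and let $\beta(M)\in\mathcal B(\C)\otimes\Q$ be its Bloch invariant \cite{NY2}. A bar denotes complex conjugation.

\begin{theorem}\label{thm1}
If a hyperbolic $3$-manifold $M$ virtually bounds, then
$$\beta(M)+\overline{\beta(M)}=0\qquad\text{and}\qquad k(M)=\overline{k(M)}.$$
In particular, no hyperbolic $3$-manifold with invariant trace field of odd degree virtually bounds, whether it is closed or has any number of cusps.
\end{theorem}

For example, no finite cover of the Weeks manifold bounds geometrically, since its field is cubic. The same holds for the Meyerhoff manifold, whose quartic field has discriminant $-283$ and hence no quadratic subfield (see \cite{MaRe} for these fields). The restriction on the degree is optimal, and for the fields of arithmetic manifolds the condition $k=\overline k$ is the only one.

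\begin{cor}\label{cor:sharp}
The degrees of the invariant trace fields of geometrically bounding $3$-manifolds are exactly the positive even integers. A non-real number field $k\subset\C$ with one complex place is the invariant trace field of such a manifold if and only if $k=\overline k$.
\end{cor}

Let $K_m$ be the $m$-twist knot, numbered as in \cite{KRR}. It is hyperbolic for $m\geq2$, and $K_2$ is the figure-eight knot, whose complement bounds geometrically by Slavich \cite{S}. It is shown in \cite{KRR} that $\mathbb S^3\smallsetminus K_m$ does not bound when $m$ is odd. We settle the whole family, up to commensurability.

\begin{theorem}\label{thm2}
For $m\geq2$, the manifold $\mathbb S^3\smallsetminus K_m$ virtually bounds if and only if $m=2$.
\end{theorem}

The density of cusp shapes led the authors of \cite{KRR} to expect that most single-cusped manifolds do not bound. We prove a statement of this kind in terms of Dehn filling. A filling of $n$ cusps is given by $n$ pairs of coprime integers. A set of fillings has \emph{density zero} if its proportion among the fillings with coefficients in $[-T,T]$ tends to $0$ as $T\to\infty$.

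\begin{theorem}\label{thm3}
Choose $n\geq1$ of the cusps of a hyperbolic $3$-manifold. The hyperbolic Dehn fillings of these cusps that virtually bound form a set of density zero. If $n=1$, this set is finite.
\end{theorem}

It is also pointed out in \cite{KRR} that no manifold with a field of odd degree is known to embed geodesically. Our last result restricts where such an embedding could take place.

\begin{theorem}\label{thm4}
Suppose that $\beta(M)+\overline{\beta(M)}\neq0$, as is the case if $k(M)$ has odd degree. If $M$ embeds geodesically in a hyperbolic $4$-manifold $N$, then $\pi_1(N)$ is not commensurable with a reflection group, and its adjoint trace field is not totally real.
\end{theorem}

This rules out all pseudo-arithmetic $N$ in the sense of Emery and Mila \cite{EM}, a class that contains the arithmetic manifolds and their usual hybrids. It also rules out the non-pseudo-arithmetic manifolds recently found by Kolpakov \cite{K}, which come from reflection groups.

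\begin{rem}
We do not prove that these manifolds fail to embed geodesically. Cutting $N$ along a non-separating $M$ produces two boundary components whose obstructions cancel, so our method does not decide this question. Nor do we decide whether an arithmetic $M$ with $k(M)=\overline{k(M)}$ that is not of simplest type virtually bounds.
\end{rem}

Theorem~\ref{thm1} and Corollary~\ref{cor:sharp} are proved in Section~\ref{sec:bloch}. Theorems~\ref{thm2}, \ref{thm3} and \ref{thm4} are proved in Sections~\ref{sec:twist}, \ref{sec:filling} and \ref{sec:embedding}, respectively.

\section{Bloch invariants of geometric boundaries}\label{sec:bloch}

In this section we attach degree $3$ cohomology classes to a hyperbolic $4$-manifold, and evaluate them on geodesic hypersurfaces in Proposition~\ref{prop:class}. Theorem~\ref{thm1} then follows from volume rigidity.

\subsection{The Borel class}
We use Goncharov's cocycle \cite{G}, in the everywhere defined form given by Bucher, Burger and Iozzi \cite{BBI}.

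Let $F_0,\dots,F_3$ be complete flags in $\C^n$. Write $F_i^j$ for the $j$-dimensional subspace of $F_i$, and choose $e_i^j\in F_i^{j+1}\smallsetminus F_i^j$. For $J=(j_0,\dots,j_3)\in\{0,\dots,n-1\}^4$, set
$$Q_J=\big(F_0^{j_0+1}+\dots+F_3^{j_3+1}\big)\big/\big(F_0^{j_0}+\dots+F_3^{j_3}\big).$$
If $\dim Q_J=2$ and the four vectors $e_i^{j_i}$ are non-zero in $Q_J$, they give four points of $\PP(Q_J)\cong\partial\HH^3$, and we let $\vol_J$ be the signed volume of the ideal tetrahedron that they span. Otherwise we let $\vol_J=0$. The function
$$B_n(F_0,\dots,F_3)=\sum_J\vol_J$$
is $PGL_n(\C)$-invariant and alternating, and it satisfies the cocycle identity on every $5$-tuple of flags \cite{BBI}. Note that $B_2$ is the signed volume of an ideal tetrahedron. We extend $B_n$ multilinearly to finitely supported probability measures on the flag variety. The three properties persist.

\begin{defn}
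Let $X$ be a compact connected manifold, possibly with boundary. A representation $\theta\colon\pi_1(X)\to PGL_n(\C)$ is \emph{admissible} if the fundamental group of each boundary component has a finite orbit on the flag variety. A \emph{decoration} of $\theta$ is an equivariant map $x\mapsto\mu_x$ from the universal cover $\widetilde X$ to finitely supported probability measures on flags, constant on each component of $\partial\widetilde X$.
\end{defn}

No continuity is required, so every admissible representation has a decoration. Assign the number $B_n(\mu_{x_0},\dots,\mu_{x_3})$ to each singular simplex of $\widetilde X$ with vertices $x_0,\dots,x_3$. This gives an invariant cocycle, which vanishes on $\partial\widetilde X$ because $B_n$ is alternating. For a second decoration $\mu'$, the two cocycles differ by the coboundary of
$$\sum_{j=0}^2(-1)^jB_n(\mu_{x_0},\dots,\mu_{x_j},\mu'_{x_j},\dots,\mu'_{x_2}),$$
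which vanishes on $\partial\widetilde X$ for the same reason. Thus we obtain a class
$$b(\theta)\in H^3(X,\partial X;\R)$$
that depends only on the conjugacy class of $\theta$, and is natural under maps of pairs.

\begin{lemma}\label{lem:sum}
Suppose that $\theta\colon\pi_1(X)\to PGL_4(\C)$ preserves both summands of a splitting $\C^4=E_1\oplus E_2$ into planes, and induces admissible representations $\rho_1,\rho_2$ on $\PP(E_1),\PP(E_2)$. Then $\theta$ is admissible and $b(\theta)=b(\rho_1)+b(\rho_2)$.
\end{lemma}

\begin{proof}
To lines $\ell\subset E_1$ and $\ell'\subset E_2$ associate the flag $\ell\subset E_1\subset E_1\oplus\ell'$. This turns the product of decorations of $\rho_1$ and $\rho_2$ into a decoration of $\theta$. Consider four such flags. If $J$ has an entry $\leq1$ and an entry $\geq2$, one of the four vectors is zero in $Q_J$. In the other cases $\dim Q_J\leq1$, unless $J=(0,0,0,0)$ or $J=(2,2,2,2)$. These two terms are $B_2(\ell_0,\dots,\ell_3)$ and $B_2(\ell'_0,\dots,\ell'_3)$.
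\end{proof}

\subsection{Balanced manifolds}
For a hyperbolic manifold $M$, let $M_0$ be the compact manifold obtained by removing small cusp neighbourhoods. If $M$ is oriented, let $[M]$ be the fundamental class of $(M_0,\partial M_0)$.

Let $M$ be an oriented hyperbolic $3$-manifold with holonomy $\rho$. The \emph{volume} of an admissible representation $\rho'\colon\pi_1(M)\to PGL_2(\C)$ is $\vol(\rho')=\langle b(\rho'),[M]\rangle$. We have $\vol(\rho)=\vol(M)$ and $\vol(\overline{\rho'})=-\vol(\rho')$. We shall use the following volume rigidity theorem.

\begin{theorem}[{see \cite[Theorem 1]{BBI}}]\label{thm:rigidity}
If $|\vol(\rho')|=\vol(M)$, then $\rho'$ is conjugate to $\rho$ or to $\overline\rho$.
\end{theorem}

Applying a field automorphism $\sigma\in\Aut(\C)$ to the matrix entries of $\rho$ and $\overline\rho$, we get representations $\sigma\rho$ and $\sigma\overline\rho$. They are admissible, since they send cusp groups to unipotent groups.

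\begin{defn}
Set $\delta_\sigma(M)=\vol(\sigma\rho)+\vol(\sigma\overline\rho)$. We call $M$ \emph{balanced} if $\delta_\sigma(M)=0$ for all $\sigma\in\Aut(\C)$.
\end{defn}

The number $\delta_\sigma(M)$ is multiplied by the degree under finite covers, and changes sign with the orientation. Hence being balanced is a commensurability invariant.

By \cite[\S4]{NY2}, the cross-ratios of a fundamental cycle of $M$, decorated by points of $\PP^1(\C)$, represent $\beta(M)$. Thus, if $\beta(M)=\sum_r[\zeta_r]$ and $D$ is the Bloch--Wigner dilogarithm, then
\begin{equation}\label{eq:delta}
\delta_\sigma(M)=\sum_rD(\sigma\zeta_r)+\sum_rD(\sigma\overline{\zeta_r}).
\end{equation}
The class $\beta(M)$ comes from the Bloch group of a number field. By Borel's theorem, such a class vanishes rationally if and only if $D$ vanishes on all its Galois conjugates (see \cite{NY1,NY2}). Therefore \emph{$M$ is balanced if and only if $\beta(M)+\overline{\beta(M)}=0$}.

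The next statement sharpens the observation, due to Neumann and Yang \cite{NY1}, that $\beta(M)+\overline{\beta(M)}\neq0$ when $k(M)\cap\overline{k(M)}\subset\R$.

\begin{prop}\label{prop:field}
If $M$ is balanced, then $k(M)=\overline{k(M)}$, and this field has even degree.
\end{prop}

\begin{proof}
The field $k=k(M)$ is generated by the numbers $\tr^2\rho(\gamma)$, for $\gamma\in\pi_1(M)$. Let $\sigma\in\Aut(\C)$ fix $k$ pointwise. Then the irreducible representations $\Ad\sigma\rho$ and $\Ad\rho$ have the same character $\tr^2\rho-1$. They are therefore conjugate in $SO_3(\C)=PGL_2(\C)$, so $\vol(\sigma\rho)=\vol(M)$.

As $M$ is balanced, $\vol(\sigma\overline\rho)=-\vol(M)$. By Theorem~\ref{thm:rigidity} and the sign, $\sigma\overline\rho$ is conjugate to $\overline\rho$. So $\sigma$ fixes $\overline k$ pointwise. Since $\sigma$ was arbitrary, $\overline k\subset k$, and hence $\overline k=k$. Finally $k\not\subset\R$, so complex conjugation is an automorphism of $k$ of order two.
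\end{proof}

\subsection{Geodesic hypersurfaces}
Suppose that an oriented hyperbolic $3$-manifold $M$ is embedded geodesically in a hyperbolic $4$-manifold $N$. If the cusp neighbourhoods of $N$ are small enough, we may take $M_0=M\cap N_0$, and $M$ defines a class $[M]\in H_3(N_0,\partial N_0)$. The homology and cohomology of $(N_0,\partial N_0)$ do not depend on the choice of the neighbourhoods.

\begin{prop}\label{prop:class}
For each $\sigma\in\Aut(\C)$ there is a class $b_\sigma\in H^3(N_0,\partial N_0;\R)$ such that $\langle b_\sigma,[M]\rangle=\delta_\sigma(M)$ for every such $M\subset N$.
\end{prop}

\begin{proof}
Let $\mathbf H$ be Hamilton's quaternions, so that $\Isom^+(\HH^5)=SL_2(\mathbf H)/\{\pm1\}$. Under the standard inclusions
$$PSL_2(\C)=\Isom^+(\HH^3)\subset\Isom^+(\HH^4)\subset\Isom^+(\HH^5),$$
the first group consists of the matrices with entries in $\C\subset\mathbf H$. The algebra embedding
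$$M_2(\mathbf H)\to M_4(\C),\qquad A+Bj\mapsto\begin{pmatrix}A&B\\-\overline B&\overline A\end{pmatrix}$$
induces a homomorphism $\Isom^+(\HH^4)\to PGL_4(\C)$. It sends $g\in PSL_2(\C)$ to $\diag(g,\overline g)$, and parabolic translations to unipotent elements. Let $\theta$ be its composition with the holonomy of $N$.

By Bieberbach's theorem, each cusp group of $N$ has a finite-index subgroup of translations. Under $\sigma\theta$ these become commuting unipotents, so they fix a flag. Thus $\sigma\theta$ is admissible, and we set $b_\sigma=b(\sigma\theta)$.

Now let $M\subset N$ be as above. After conjugating in $\Isom^+(\HH^4)$, we may assume that $M$ lifts to the standard $\HH^3$ with its standard orientation. Both manifolds are orientable, so $\pi_1(M)$ preserves the orientation and the two sides of $\HH^3$. Hence it acts through its holonomy $\rho\colon\pi_1(M)\to PSL_2(\C)$. The restriction of $\sigma\theta$ to $\pi_1(M)$ is then block diagonal, and induces $\sigma\rho$ and $\sigma\overline\rho$ on the two blocks. We conclude by naturality and Lemma~\ref{lem:sum}.
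\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Since being balanced is a commensurability invariant, we may assume that $M=\partial W$. Let $N$ be the double of $W$. The chain $W\cap N_0$ shows that $[M]=0$ in $H_3(N_0,\partial N_0)$. By Proposition~\ref{prop:class}, $M$ is balanced, that is, $\beta(M)+\overline{\beta(M)}=0$. The rest follows from Proposition~\ref{prop:field}.
\end{proof}

\subsection{Arithmetic boundaries}
For Corollary~\ref{cor:sharp} we need a supply of boundaries. The idea of cutting along a one-sided hypersurface is due to Long and Reid \cite{LR2}, and that of embedding it as the fixed set of a reflection goes back to Millson \cite{Mi}. We include the argument for completeness.

\begin{prop}\label{prop:simplest}
Every arithmetic hyperbolic $3$-manifold of simplest type virtually bounds.
\end{prop}

\begin{proof}
The commensurability class is defined by a form $q=\langle a_1,\dots,a_4\rangle$ over the integers $\calO$ of a totally real field, where $a_1,a_2,a_3>0>a_4$ and all other conjugates of $q$ are positive definite. Consider the lattice $\Lambda=SO_0(q\oplus\langle1\rangle,\calO)$ in $\Isom^+(\HH^4)$, and let $\Lambda(n)$ be its principal congruence subgroup of level $n\in\Z$. Only finitely many primes $\ell$ are orders of elements of $\Lambda$, and $\Lambda(3)$ is torsion-free by Minkowski's lemma.

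Choose $g_0\in SO_0(\langle a_2,a_3,a_4\rangle,\calO)$ of infinite order, and set $g=\diag(-1,g_0,-1)\in\Lambda$. Let $r$ be the order of $g$ modulo $3$. Since $g$ has infinite order, the $\ell$-part of its order modulo $\ell^j$ is unbounded as $j\to\infty$. So there is a multiple $n$ of $3$ such that the order of $g$ modulo $n$ is divisible by $r\ell$ for each of the above primes $\ell$.

The group $\Lambda'=\langle g\rangle\Lambda(n)$ is torsion-free. Indeed, if $t\in g^a\Lambda(n)$ has prime order $\ell$, then $r\ell$ divides $a\ell$. Hence $t\in\Lambda(3)$, which is impossible.

The reflection $\diag(1,1,1,1,-1)$ normalises $\Lambda'$, and so induces an involution of $N=\HH^4/\Lambda'$. The hyperplane $x_5=0$ projects onto a component $S$ of its fixed set, which is therefore embedded. As $g$ exchanges the sides of this hyperplane, $S$ is one-sided. Cutting $N$ along $S$ gives a hyperbolic $4$-manifold whose boundary is a connected double cover of $S$. This boundary lies in the commensurability class defined by $q$.
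\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sharp}]
Both conditions are necessary by Theorem~\ref{thm1}. The non-real fields with one complex place and $k=\overline k$ are the fields $k_0(\sqrt{-d})$, where $k_0$ is totally real and $d\in k_0$ is a positive integer of $k_0$ whose other conjugates are negative. They exist in every even degree. Such a field is the invariant trace field of the class defined by $\langle1,1,1,-d\rangle$ \cite[\S10.2]{MaRe}, so Proposition~\ref{prop:simplest} applies.
\end{proof}

\section{Twist knots}\label{sec:twist}

The invariant trace field of $K_m$ has degree $m$ by Hoste and Shanahan \cite{HS}, so Theorem~\ref{thm1} takes care of odd $m$. In this section $m=2n$ with $n\geq1$.

We recall the description of the fillings of the Whitehead link by Neumann and Reid \cite[\S6]{NR}, see also \cite[Appendix A]{FG}. When one cusp is kept complete, the four ideal tetrahedra of the link complement have shapes $x,-1/x,x,-1/x$. The meridian and longitude of the other cusp have holonomies $x(x+1)/(x-1)$ and $x^4$. The complement of $K_{2n}$ is the $(1,n)$-filling. Its hyperbolic structure comes from a solution $x_0\neq\pm i$ of $f(x)=1$, where
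$$f(x)=x^{d}\,\frac{x+1}{x-1},\qquad d=4n+1,$$
and its Bloch invariant is $2[x_0]+2[-1/x_0]$.

Put $z=x-1/x$. The equation $f(x)=1$ is invariant under $x\mapsto-1/x$, and we have
$$x^{4n+2}+x^{4n+1}-x+1=(x^2+1)\,x^{2n}R(z),\qquad R(z)=z^{2n}+z^{2n-1}+\dots\in\Z[z].$$
The function $2D(x)+2D(-1/x)=2D(x)-2D(-x)$ depends only on $z$. We denote it by $v(z)$, and note that $v(\overline z)=-v(z)$.

\begin{lemma}\label{lem:twist}
The roots of $R$ have negative real part, and $v$ takes distinct values at distinct roots.
\end{lemma}

\begin{proof}
The critical points of $f$ in $\C\smallsetminus\{0,\pm1\}$ are given by $z=2/d$. So $\pm i$ are simple solutions of $f(x)=1$, and they are the only solutions on the unit circle. Hence each root of $R$ equals $x-1/x$ for some $x$ in
$$\gamma=\{x:\ |x|>1,\ |f(x)|=1\}.$$
Writing $x=e^{t+i\vartheta}$, the condition $|f(x)|=1$ reads $-\cos\vartheta=\cosh(t)\tanh(d\cdot t)$. The right-hand side increases from $0$ to $\infty$ for $t>0$. Thus $\gamma$ is a single arc, a graph over $\pi/2<\vartheta<3\pi/2$, and $\re z=2\sinh t\cos\vartheta<0$ on $\gamma$.

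In particular $\gamma$ contains no critical point of $f$, so $\arg f$ has non-zero derivative along $\gamma$. From $\mathrm dD(x)=\log|x|\,\mathrm d\arg(1-x)-\log|1-x|\,\mathrm d\arg x$ we obtain, along $\gamma$,
$$\tfrac12\,\mathrm dv=\log|x|\,\mathrm d\arg\frac{1-x}{1+x}-\log\left|\frac{1-x}{1+x}\right|\mathrm d\arg x=-\log|x|\,\mathrm d\arg f.$$
So $v$ is strictly monotone on $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
By \cite{S} and Theorem~\ref{thm1}, it remains to show that $n=1$ if the complement of $K_{2n}$ is balanced. The roots of $R$ add up to $-1$. By Lemma~\ref{lem:twist}, those of each irreducible factor add up to a negative integer. Hence $R$ is irreducible.

Let $z_0=x_0-1/x_0$. By \eqref{eq:delta}, for every $\sigma\in\Aut(\C)$ we have
$$v(\sigma\overline{z_0})=-v(\sigma z_0)=v(\overline{\sigma z_0}),$$
so $\sigma\overline{z_0}=\overline{\sigma z_0}$ by Lemma~\ref{lem:twist}. The conjugates of the algebraic integer $-(z_0+\overline{z_0})$ are therefore the positive real numbers $-2\re\sigma z_0$. Their geometric mean is at least $1$, while their arithmetic mean is $2/\deg R=1/n$. Thus $n=1$.
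\end{proof}

\section{Filling the cusps}\label{sec:filling}

The purpose of this section is to prove Theorem~\ref{thm3}. Being balanced is a condition on all Galois conjugates of the holonomy, so we first show that these conjugates are well spread out.

\subsection{Galois conjugates}
A sequence of algebraic points on an irreducible variety over $\Qbar\subset\C$ is \emph{generic} if each proper subvariety contains only finitely many of its terms. Every Zariski dense set of algebraic points contains a generic sequence.

\begin{lemma}\label{lem:conj}
Let $Y$ be an irreducible affine variety of dimension $e\geq1$ over $\Qbar$, let $g_1,\dots,g_p$ be invertible regular functions on $Y$, and let $(y_\nu)$ be a generic sequence. Suppose that there are integer $e\times p$ matrices $(a^\nu_{jr})$ with
$$\prod_rg_r(y_\nu)^{a^\nu_{jr}}=1\qquad(j=1,\dots,e),$$
which converge to a real matrix $(a_{jr})$ after their rows are rescaled by positive real numbers.

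Let $y\in Y(\C)$ be a smooth point at which the functions $z_j=\sum_ra_{jr}\log g_r$ are purely imaginary and form local coordinates. Then every neighbourhood $U$ of $y$ contains a Galois conjugate of $y_\nu$ for all large $\nu$.
\end{lemma}

The proof combines Habegger's use of Siu's inequality to bound heights \cite{Ha} with the variational method of Szpiro, Ullmo and Zhang \cite{SUZ}. See \cite{DM} for related equidistribution results with real divisors, and \cite{J} for height bounds on Dehn fillings. We use two facts.
\begin{itemize}
\item \emph{Siu's inequality} \cite[Theorem 2.2.15]{La}: if $L,H$ are nef $\Q$-divisors on an $e$-dimensional projective variety and $L^e>e\,L^{e-1}\cdot H$, then $L-H$ is big.
\item \emph{Zhang's inequality} \cite[Theorem 1.10]{Zh}: if $\calL$ is an ample line bundle $L$ with a semipositive adelic metric, then $\liminf h_{\calL}(y_\nu)\geq\calL^{e+1}/((e+1)L^e)$ for every generic sequence.
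\end{itemize}
Heights and arithmetic intersection numbers are normalised to be independent of the ground field. For sequences of bounded height, Zhang's inequality also holds when $L$ is nef and big: add a small multiple of an ample semipositive bundle, and let the multiple tend to zero.

\begin{proof}
Replace $Y$ by its smooth locus, and let $Z$ be a smooth projective compactification. Let $F\subset\C$ be a totally imaginary number field over which $Y$, $Z$ and the $g_r$ are defined. Fix an ample divisor $H$ on $Z$ with a height function $h_H\geq1$, and let $h$ be the Weil height on $\PP^1$. Below, $T$ is a large integer, and $c,C$ denote positive constants that depend on neither $T$ nor $\nu$. We have $h\circ g_r\leq Ch_H$ on $Y(\Qbar)$.

Set $f_j=\prod_rg_r^{\lfloor Ta_{jr}\rfloor}$. The map $f=(f_1,\dots,f_e)$ extends to a morphism $Z_T\to(\PP^1)^e$, where $Z_T$ is a smooth blow-up of $Z$ away from $Y$. Let $\calL$ be the pull-back of $\calO(1,\dots,1)$ with its canonical adelic metric, and let $L$ be the underlying nef line bundle. Then $\calL$ is semipositive, $\calL^{e+1}=0$ and $h_{\calL}=\sum_jh\circ f_j$.

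\emph{Step 1: degrees.}
The functions $w_j=\sum_rT^{-1}\lfloor Ta_{jr}\rfloor\log g_r-z_j(y)$ converge uniformly to $z_j-z_j(y)$ near $y$. So there is $\varepsilon>0$ such that, for all large $T$, the map $w$ identifies an open subset of $U$ with the ball $|w|<2\varepsilon$. On this ball $\log|f_j|=T\re w_j$. The measure $c_1(\calL)^e$ is $e!$ times the pull-back of the Haar measure of $(\mathbb S^1)^e$. On the ball it is therefore $e!\,(T/2\pi)^e$ times Lebesgue measure on $\{\re w=0\}$. Its total mass is $L^e$, so $L^e\geq cT^e$.

On the other hand, the polar divisor of $f_j$ is bounded by $CT$ times the pull-back of the zeros and poles of the $g_r$. So $CTH-L$ is equivalent to an effective divisor, where $H$ is pulled back to $Z_T$. As $L$ and $H$ are nef,
\begin{equation}\label{eq:degrees}
cT^e\leq L^e\leq CT^e,\qquad L^{e-1}\cdot H\leq CT^{e-1}.
\end{equation}

\emph{Step 2: heights.}
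Let $\tilde a^\nu_{jr}$ be the rescaled entries. At every place $v$ we have $\sum_r\tilde a^\nu_{jr}\log|g_r(y_\nu)|_v=0$. For fixed $T$ and large $\nu$ we also have $|\lfloor Ta_{jr}\rfloor-T\tilde a^\nu_{jr}|\leq2$, and thus
$$\big|\log|f_j(y_\nu)|_v\big|\leq2\sum_r\big|\log|g_r(y_\nu)|_v\big|.$$
Summing over the places gives $h_{\calL}(y_\nu)\leq Ch_H(y_\nu)$ for large $\nu$.

By \eqref{eq:degrees} and Siu's inequality, $L-\kappa TH$ is big for some rational $\kappa>0$ independent of $T$. Hence $h_{\calL}\geq\kappa Th_H-O_T(1)$ outside a proper subvariety. Applying both estimates for one large value of $T$, we see that $h_H(y_\nu)$ is bounded. The first estimate then gives, for every large $T$,
\begin{equation}\label{eq:small}
\limsup_{\nu\to\infty}h_{\calL}(y_\nu)\leq C.
\end{equation}

\emph{Step 3: changing the metric in $U$.}
Consider the pluriharmonic function
$$\psi(w)=\frac\varepsilon4+\frac1{2\varepsilon}\re\sum_jw_j^2.$$
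For $|w|=\varepsilon$ we have $\psi=|\re w|^2/\varepsilon-\varepsilon/4<\sum_j|\re w_j|$. So the function
$$\phi=\frac T2\max\Big(0,\ \psi-\sum_j|\re w_j|\Big)\quad\text{on }|w|\leq\varepsilon,$$
extended by zero, is continuous and supported in $U$. Let $\calL'$ be obtained from $\calL$ by multiplying the metric at the place $F\subset\C$ by $e^{-\phi}$. On $|w|\leq\varepsilon$ its local weight is
$$\sum_j\max(0,T\re w_j)+\phi=\frac T2\Big(\sum_j\re w_j+\max\Big(\sum_j|\re w_j|,\ \psi\Big)\Big).$$
This is plurisubharmonic, so $\calL'$ is semipositive. Moreover $\phi\geq0$ everywhere, and $\phi\geq T\varepsilon/16$ where $\re w=0$ and $|w|\leq\varepsilon/2$. By Step 1,
$$(\calL')^{e+1}=\calL^{e+1}+\frac2{[F:\Q]}\sum_{a=0}^e\int\phi\;c_1(\calL)^a\wedge c_1(\calL')^{e-a}\geq c\int\phi\;c_1(\calL)^e\geq cT^{e+1}.$$
Zhang's inequality and \eqref{eq:degrees} give $\liminf h_{\calL'}(y_\nu)\geq cT$. Fix $T$ so that this exceeds the bound in \eqref{eq:small}. Then $h_{\calL'}(y_\nu)\neq h_{\calL}(y_\nu)$ for all large $\nu$. The two metrics agree outside $U$, so some conjugate of $y_\nu$ over $F$ lies in $U$.
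\end{proof}

\subsection{Balanced fillings}
Let $M$ be a hyperbolic $3$-manifold with $n$ chosen cusps. Subdivide its Epstein--Penner decomposition into ideal tetrahedra, some possibly flat. Consider the variety of shapes $(\zeta_1,\dots,\zeta_t)\in(\C\smallsetminus\{0,1\})^t$ that satisfy the edge equations and keep the other cusps complete. Let $X$ be its component through the complete structure $x_0$. It is defined over $\Qbar$. The holonomies $m_j,l_j$ of a basis of the $j$-th chosen cusp are, up to sign, monomials in the $\zeta_r$ and $1-\zeta_r$. Put $V=\sum_rD(\zeta_r)$. This function is real-analytic on $(\C\smallsetminus\{0,1\})^t$, and $V(\overline x)=-V(x)$.

The following facts are standard, see \cite{NZ}, \cite[Appendix B]{BP} and \cite[\S2]{NY2}.
\begin{enumerate}
\item The point $x_0$ is smooth, and the functions $u_j=\log m_j$ are local coordinates centred there. We have $v_j:=\log l_j=\tau_j(u)u_j$, where $\tau_j$ is holomorphic and even, and $\tau_j(0)\notin\R$.
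\item Near $x_0$, the function $V$ is even in $u$, and
$$V=\vol(M)-\tfrac14\sum_j|\im\tau_j(0)|\,|u_j|^2+O(|u|^4).$$
\item Let $s=(p_j,q_j)_{j=1}^n$ be a tuple of coprime pairs, each outside a certain finite set. There is a unique point $x_s$ near $x_0$ with $p_ju_j+q_jv_j=2\pi i$ for all $j$. It is algebraic and gives the hyperbolic structure of the filling $M(s)$, and $\beta(M(s))=\sum_r[\zeta_r(x_s)]$.
\end{enumerate}

Let $\overline X$ be the complex conjugate variety. We mark with a prime the corresponding functions on $\overline X$, so that $u_j'(\overline x)=\overline{u_j(x)}$. Set
$$y_s=(x_s,\overline{x_s})\in X\times\overline X,$$
and let $\mathcal S$ be the set of $s$ as in (3) for which $M(s)$ is balanced. By \eqref{eq:delta}, if $s\in\mathcal S$, then every Galois conjugate $(x,x')$ of $y_s$ satisfies
\begin{equation}\label{eq:V}
V(x)+V(x')=0.
\end{equation}

Any sequence of tuples has a subsequence along which each $(p_j,q_j)/\|(p_j,q_j)\|$ converges to a unit vector $(a_j,b_j)$. Given such a subsequence, we write
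$$z_j=a_ju_j+b_jv_j,\qquad z'_j=a_ju'_j+b_jv'_j.$$
By (1), these are local coordinates on $X$ at $x_0$ and on $\overline X$ at $\overline{x_0}$, respectively.

\begin{prop}\label{prop:notdense}
The set $\{y_s:s\in\mathcal S\}$ is not Zariski dense in $X\times\overline X$.
\end{prop}

\begin{proof}
Otherwise it contains a generic sequence, and we may assume that the directions converge as above. Each $y_s$ satisfies the $2n$ equations $m_j^{p_j}l_j^{q_j}=1$ and $(m'_j)^{p_j}(l'_j)^{q_j}=1$. Choose $x\neq x_0$ close to $x_0$ with all $z_j(x)$ purely imaginary. By Lemma~\ref{lem:conj}, the point $(x,\overline{x_0})$ is a limit of Galois conjugates of the $y_s$. So it satisfies \eqref{eq:V}, which means that $V(x)=V(x_0)$. This contradicts (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
The tuples excluded in (3) have density zero, and are finite in number if $n=1$. By Theorem~\ref{thm1}, it suffices to prove both assertions for $\mathcal S$.

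By Proposition~\ref{prop:notdense}, some non-zero regular function on $X\times\overline X$ vanishes at $y_s$ for all $s\in\mathcal S$. Let $G(u,u')$ be its Taylor series at $(x_0,\overline{x_0})$, and let $G_0$ be the first non-zero homogeneous term. For $\xi=(p_j,q_j)_j\in(\R^2\smallsetminus0)^n$, put $\omega_j(\xi)=2\pi i/(p_j+q_j\tau_j(0))$. The map $\omega$ is a diffeomorphism onto $(\C^*)^n$. Hence the set $\Omega$ of $\xi$ with $G_0(\omega(\xi),\overline{\omega(\xi)})\neq0$ is open and has full measure.

If $s/T$ stays in a compact subset of $\Omega$, then $u(x_s)=T^{-1}\omega(s/T)+o(T^{-1})$ uniformly as $T\to\infty$. For large $T$ it follows that $G$ does not vanish at $y_s$, so $s\notin\mathcal S$. We can take the compact subset to be a finite union of cubes that fills all but an arbitrarily small part of $[-1,1]^{2n}$. Since tuples of coprime pairs have positive density in $\Z^{2n}$, the set $\mathcal S$ has density zero.

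Now let $n=1$, and suppose that $\mathcal S$ is infinite. By Proposition~\ref{prop:notdense}, some irreducible curve $Y\subset X\times\overline X$ contains $y_{s_\nu}$ for a sequence of distinct $s_\nu=(p_\nu,q_\nu)\in\mathcal S$. These points are distinct, so they form a generic sequence in $Y$, and they converge to $(x_0,\overline{x_0})$. We may assume that they lie on one analytic branch of $Y$ at this point, parametrised by a disc $\Delta$, and that their directions converge to $(a,b)$.

Both $z$ and $z'$ are holomorphic on $\Delta$ and vanish at its centre, and $z$ is not constant. So $\Delta$ contains a short open arc $\gamma$, ending at the centre, along which $z$ is purely imaginary, $Y$ is smooth, and $z$ is a local coordinate. Apply Lemma~\ref{lem:conj} to $Y$ and the functions $m,l$. Each point $(x,x')$ of $\gamma$ is then a limit of conjugates of the $y_{s_\nu}$. These conjugates satisfy \eqref{eq:V} and $p_\nu\log|m'|+q_\nu\log|l'|=0$. In the limit we get
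$$V(x)=V(\overline{x'}),\qquad\re z'(x')=0.$$
Thus $x$ and $\overline{x'}$ both lie on the real curve $\{\re z=0\}\subset X$, close to $x_0$. By (1) and (2), on this curve $V$ is a strictly decreasing function of $|z|$. Therefore $z'=\pm z$ along $\gamma$, and $(z')^2=z^2$ on all of $\Delta$.

At $y_{s_\nu}$ we have $z'=\overline z$, so $z(x_{s_\nu})$ is real or purely imaginary. As $\|s_\nu\|\,z(x_{s_\nu})\to2\pi i$, it is purely imaginary for large $\nu$. At $x_{s_\nu}$ we then have
$$a\re u+b\re v=0=p_\nu\re u+q_\nu\re v.$$
Here $u\neq0$ and $v/u\notin\R$, so $\re u$ and $\re v$ are not both zero. Hence $s_\nu$ is proportional to $(a,b)$ for all large $\nu$. This is impossible for distinct coprime pairs.
\end{proof}

\section{Embedding unbalanced manifolds}\label{sec:embedding}

We finish with a second application of Proposition~\ref{prop:class}. Recall that the adjoint trace field of $N$ is generated by the traces of $\pi_1(N)$ acting on $\mathfrak{so}(4,1)$.

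\begin{proof}[Proof of Theorem~\ref{thm4}]
Let $M\subset N$ be embedded geodesically. We show that $M$ is balanced in each of the two cases to be excluded.

Suppose first that $\pi_1(N)$ is commensurable with the group $\Lambda$ generated by the reflections in the facets of a finite-volume Coxeter polytope $P$. Passing to finite covers of $N$ and $M$, we may assume that $\pi_1(N)$ is a normal subgroup of $\Lambda$, with finite quotient $G$. Let $\widehat N$ be the end compactification of $N$. Then $\widehat N/G$ is $P$ together with its ideal vertices, which is contractible. So
$$H_3(N_0,\partial N_0;\R)^G=H_3(\widehat N/G;\R)=0,$$
and in particular $\sum_{g\in G}g_*[M]=0$. Each $g(M)$, oriented by means of $g$, is a geodesically embedded copy of the oriented manifold $M$. Proposition~\ref{prop:class} gives $|G|\,\delta_\sigma(M)=0$ for all $\sigma$.

Suppose next that the adjoint trace field is totally real. As a representation of $\pi_1(M)$,
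$$\mathfrak{so}(4,1)\otimes\C\cong\Ad\rho\oplus\Ad\overline\rho\oplus(\rho\otimes\overline\rho).$$
The summands have dimensions $3,3,4$, and are irreducible by Borel's density theorem. After applying any $\sigma\in\Aut(\C)$ the character is still real, so complex conjugation permutes the isomorphism classes of $\Ad\sigma\rho$ and $\Ad\sigma\overline\rho$. If it fixes them, then $\sigma\rho$ and $\sigma\overline\rho$ are conjugate to their own complex conjugates, and both have volume zero. If it exchanges them, their volumes are opposite. In both cases $\delta_\sigma(M)=0$.
\end{proof}

\end{document}
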